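\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools,mathrsfs}
\usepackage[top=35truemm,bottom=35truemm,left=30truemm,right=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Rr}{\mathscr{R}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\ep}{\varepsilon}
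\newcommand{\ub}[1]{\underline{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Determinantal formulas for classical groups]{Determinantal formulas for classical groups via real unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
We extend Atobe's determinantal formula from ladder representations to all irreducible representations of split odd special orthogonal groups and symplectic groups over a $p$-adic field. To do so, we show that the Etingof--Freund--Ma functor, suitably normalized, carries standard and irreducible Harish-Chandra modules of real unitary groups to standard and irreducible representations of these groups, or to zero. Up to a factor coming from a general linear group, every irreducible representation arises in this way, and the ladder representations are the images of the finite dimensional modules. Among the representations of good parity with regular parameter, we determine those whose formula has coefficients $\pm1$, and prove that they are exactly those with a resolution of BGG type.
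\end{abstract}

\maketitle

\section{Introduction}
Throughout, $F$ is a finite extension of $\mathbb{Q}_p$, and $G_n$ is either the split group $\SO_{2n+1}(F)$ or $\Sp_{2n}(F)$. The standard modules form a basis of the Grothendieck group $\Rr(G_n)$ of smooth representations of finite length. We study the expansion of an irreducible representation in this basis.
\vskip 10pt

For $\GL_n(F)$, the expansion of a ladder representation with $t$ segments is a signed sum over the symmetric group $\Sy_t$. This is the determinantal formula of Tadi\'c and Lapid--M\'inguez \cite{LM}. It is a special case of a more general fact. The Arakawa--Suzuki functor \cite{AS,Su} sends Verma modules and simple modules of $\mathfrak{gl}_t$ to standard and irreducible representations, or to zero. Hence every irreducible representation has a formula involving Kazhdan--Lusztig polynomials of $\Sy_t$, and the ladder representations inherit the BGG resolution \cite{BC}.

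For $G_n$, Atobe defined ladder representations $\pi(\LL)$ and proved the first part of the following theorem. The second part is recent work of Renard.

\begin{thm}[{\cite[Theorem 4.2]{At1}}, \cite{Re}]\label{known}
Let $\pi(\LL)$ be a ladder representation of $G_n$.
\begin{enumerate}
\item There are an explicit set of permutations $\Sy(\LL)$ and direct sums of standard modules $I_\sigma(\LL)$ such that
\[
[\pi(\LL)] = p_{\mathfrak{s}}\Big(\sum_{\sigma\in\Sy(\LL)}\sgn(\sigma)[I_\sigma(\LL)]\Big),
\]
where $p_{\mathfrak{s}}$ discards the terms whose cuspidal support is not that of $\pi(\LL)$.
\item After cancellation the coefficients are $\pm1$, and the formula is the Euler characteristic of a resolution of $\pi(\LL)$ by standard modules.
\end{enumerate}
\end{thm}

Atobe showed that his formula can fail outside the ladder class \cite[Example 4.7]{At1}, and Renard asks which irreducible representations have such resolutions. In general, the multiplicities in standard modules are given by intersection cohomology on varieties of Langlands parameters \cite{So2}, and Barchini--Trapa \cite{BT} relate these numbers to real groups under certain hypotheses. The work closest to ours is that of Deng--Huang--Xu--Zhao \cite{DHXZ}. By comparing spaces of parameters, they embed Grothendieck groups of real unitary groups into those of $p$-adic classical groups, match translation functors with Jacquet functors, and compare Arthur packets. They treat unramified integral parameters for which the numbers $x_i$ below are positive. This excludes every representation with a segment $\Delta[u,-v]$ such that $u\le0$, for example the trivial representation.
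\vskip 10pt

We give a formula for every irreducible representation, and we obtain it from an exact functor. To keep the notation light, we state it here for one self-dual supercuspidal representation $\rho$ whose parameter has the type of the dual group of $G_n$, such as the trivial character when $G_n=\Sp_{2n}(F)$. For integers $z_1\le\dots\le z_s$, write $\pi(z_1^{\ep_1},\dots,z_s^{\ep_s})$ for the tempered representation with parameter $\oplus_i\,\rho\boxtimes S_{2z_i+1}$ and signs $\ep_i$. It is zero if $z_1<0$ or if equal entries carry different signs. See \S\ref{pre} for the other notation.

\begin{defi}\label{clan}
A \emph{clan} $\gamma$ of signature $(p,q)$ is a partition of $\{1,\dots,t\}$, $t=p+q$, into pairs $\{i<j\}$ and singletons $i_1<\dots<i_s$, together with signs $\eta_1,\dots,\eta_s$ on the singletons whose sum is $p-q$. For integers $x_1\le\dots\le x_t$, put
\[
I(\gamma,x)\coloneqq\bigtimes_{\{i<j\}}\Delta_\rho[x_i,-x_j]\rtimes\pi(x_{i_1}^{\eta_1},x_{i_2}^{-\eta_2},x_{i_3}^{\eta_3},\dots),
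\]
with the factors in increasing order of $x_i-x_j$. It is a direct sum of standard modules, possibly zero.
\end{defi}

We write a clan as a word in which equal digits mark a pair. Clans index the orbits $Q_\gamma$ of $\GL_p(\C)\times\GL_q(\C)$ on the flag variety of $\C^t$ (see \cite{Ya}). Let $\le$ be the closure order, let $\ell(\gamma)$ be the dimension of $Q_\gamma$ minus that of a closed orbit, and let $P_{\gamma',\gamma}(\qq)$ be the Kazhdan--Lusztig--Vogan polynomials. Our main result is Theorem \ref{det} with Corollary \ref{reg}. In the present setting it reads as follows.

\begin{thm}\label{main}
Let $\pi=L(\Delta_\rho[u_1,-v_1],\dots,\Delta_\rho[u_r,-v_r];\pi(z_1^{\ep_1},\dots,z_s^{\ep_s}))$ be any irreducible representation of $G_n$ with $u_i,v_i,z_i\in\Z$. Arrange these $t=2r+s$ integers as $x_1\le\dots\le x_t$, and define $(p,q)$ by $p+q=t$ and $p-q=\ep_1-\ep_2+\ep_3-\cdots$. There is a smallest clan $\gamma$ of signature $(p,q)$ such that the standard module of $\pi$ is a direct summand of $I(\gamma,x)$, and
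\[
[\pi]=\sum_{\gamma'\le\gamma}(-1)^{\ell(\gamma)-\ell(\gamma')}P_{\gamma',\gamma}(1)\,[I(\gamma',x)].
\]
If the $x_i$ are distinct, there is no cancellation in this sum, and the following are equivalent.
\begin{enumerate}
\item[(a)] All nonzero coefficients of $[\pi]$ in the basis of standard modules are $\pm1$.
\item[(b)] $P_{\gamma',\gamma}=1$ for all $\gamma'\le\gamma$ with $I(\gamma',x)\ne0$.
\item[(c)] There is a finite exact sequence $0\to\pi\to J^0\to J^1\to\cdots$ whose terms $J^a$ are direct sums of standard modules, no standard module occurring twice in the sequence.
\end{enumerate}
\end{thm}

No projection $p_{\mathfrak{s}}$ is needed. The ladder representations are the case where the $x_i$ are distinct and $Q_\gamma$ is the open orbit. Then (b) is automatic, and we recover the signs and a resolution as in Theorem \ref{known}.

\begin{ex}\label{ex0}
Let $\rho$ be a symplectic supercuspidal representation of $\GL_2(F)$, and let $\pi=L(\Delta_\rho[-1,-2];\pi(0^+,1^+))$. This is the representation of $\SO_{17}(F)$ for which the formula of Theorem \ref{known} fails in \cite[Example 4.7]{At1}. Here $x=(-1,0,1,2)$ and $\gamma=1{+}{-}1$. The nonzero terms are listed in Table \ref{tab}, and all have $P_{\gamma',\gamma}=1$ (see Example \ref{ex2}). So $\pi$ has a resolution whose term $J^a$ is the sum of the rows of length $3-a$.
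\end{ex}

\begin{table}[ht]
\caption{The nonzero terms in Example \ref{ex0}.}\label{tab}
\renewcommand\arraystretch{1.2}
\begin{tabular}{ccc}
\hline
$\gamma'$ & $\ell(\gamma')$ & $I(\gamma',x)$\\
\hline
$1{+}{-}1$ & $3$ & $\Delta_\rho[-1,-2]\rtimes\pi(0^+,1^+)$\\
$1{+}1{-}$ & $2$ & $\rho|\cdot|^{-1}\rtimes\pi(0^+,2^+)$\\
$1122$ & $2$ & $\Delta_\rho[1,-2]\rtimes\mathbf{1}_{\SO_1(F)}$\\
$11{+}{-}$ & $1$ & $\pi(1^+,2^+)$\\
$11{-}{+}$ & $1$ & $\pi(1^-,2^-)$\\
\hline
\end{tabular}
\end{table}

Theorem \ref{main} comes from the following analogue of the Arakawa--Suzuki theorem, which has no hypothesis of parity, integrality, regularity or positivity. The precise statement is Theorem \ref{functor}. A representation is called \emph{weakly real} if the general linear part of its cuspidal support consists of real twists of self-dual representations. The general case reduces to this one and to $\GL_n(F)$, as recalled in \S\ref{notation}.

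\begin{thm}\label{main2}
There are exact functors from Harish-Chandra modules of products of real unitary groups to representations of the groups $G_n$ which send standard modules to standard modules or zero, and irreducible modules to irreducible representations or zero. Every indecomposable weakly real representation of finite length lies in the image of one of them.
\end{thm}

In particular, the expansion of every weakly real irreducible representation is obtained by deleting terms from a character formula for real unitary groups (Corollary \ref{all}). We prove a necessary and sufficient condition for a resolution only in good parity with distinct $x_i$. When the $x_i$ repeat, we show only that (b) gives a resolution.

The Hecke algebra action underlying these functors is due to Etingof--Freund--Ma \cite{EFM}. Images of principal series, of spherical modules and of finite dimensional modules were studied in \cite{Ma,CT1,Ca,Zh}. Theorems like Theorem \ref{main2} for $\GL_n(\R)$ and $\GL_n(\C)$ are in \cite{CT2,CW}, and our treatment of parabolic induction follows the pattern of \cite{CT2}. The other two steps are an invariant-theoretic proof that irreducibility is preserved, and the identification of the images of limits of discrete series in Arthur's parametrization. We do not use the $p$-adic Kazhdan--Lusztig conjecture, nor Theorem \ref{known}.
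\vskip 10pt

In \S\ref{pre} we collect the known results that we need. In \S\ref{sec:functor} we define the functor and prove Theorem \ref{main2}. The determinantal formula is stated, illustrated and proved in \S\ref{sec:det}.

\section{Preliminaries}\label{pre}

\subsection{Notation}\label{notation}
We use the notation of \cite{At1}. Normalized parabolic induction is written $\times$ and $\rtimes$. The Steinberg representation $\Delta_\rho[x,y]$ is the socle of $\rho|\cdot|^x\times\rho|\cdot|^{x-1}\times\dots\times\rho|\cdot|^y$. It is the trivial representation of $\GL_0(F)$ if $y=x+1$, and zero if $y>x+1$. A \emph{standard module} is a representation
\[
\Delta_{\rho_1}[x_1,y_1]\times\dots\times\Delta_{\rho_r}[x_r,y_r]\rtimes\pi_0,\qquad x_1+y_1\le\dots\le x_r+y_r<0,
\]
with $\rho_i$ unitary and $\pi_0$ irreducible and tempered. Its socle $L(\Delta_{\rho_1}[x_1,y_1],\dots;\pi_0)$ is irreducible, and this gives the Langlands classification. The derivative $D_{\rho|\cdot|^z}(\pi)$ is the coefficient of $\rho|\cdot|^z$ in the semisimplified Jacquet module of $\pi$ along the relevant maximal parabolic subgroup.

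Choose one member from each pair $\{\rho,\rho^\vee\}$ of unitary supercuspidal representations that are not self-dual. Every irreducible representation of $G_n$ is of the form $\tau\rtimes\pi$, where $\pi$ is weakly real and $\tau$ is supported on real twists of the chosen members \cite[\S4]{Ta}. Multiplying the expansions of $[\tau]$ and $[\pi]$ gives that of $[\tau\rtimes\pi]$. Since the first is known, we consider only weakly real representations from now on.

\subsection{Tempered representations}\label{temp}
Fix a finite set $\Sc$ of self-dual supercuspidal representations of general linear groups. For $\rho\in\Sc$, let $c_\rho\in\{0,\frac12\}$ be such that $\rho\boxtimes S_{2z+1}$ has the type of the dual group exactly when $z\in c_\rho+\Z$. Most objects below are families indexed by $\Sc$, and we omit the index when only one $\rho$ is involved.

A \emph{signed sequence} $(x,\eta)$ consists, for each $\rho$, of numbers $x_1\le\dots\le x_t$ in $c_\rho+\Z$ and signs $\eta_1,\dots,\eta_t$. It is \emph{nondegenerate} if $\eta_i\ne\eta_{i+1}$ whenever $x_i=x_{i+1}$. Its \emph{defect} is the family $\delta_\rho=\sum_i\eta_i$. Put
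\[
\phi=\bigoplus_\rho\bigoplus_i\rho\boxtimes S_{2x_i+1},\qquad \ep_i=(-1)^{i-1}\eta_i .
\]
For each $\rho$ we have $t\equiv\delta_\rho\bmod2$ and $\prod_i\ep_i=(-1)^{\delta_\rho(\delta_\rho-1)/2}$. So the conditions for $(\phi,\ep)$ to be a parameter for some $G_n$ (the parity of $\dim\phi$, $\det\phi=1$, and the product of all signs being $1$) depend only on $\delta$. \emph{We fix $\delta$ satisfying them, and all signed sequences will have defect $\delta$.}

Define $\pi(x,\eta)$ to be Arthur's tempered representation $\pi(\phi,\ep)$, with the summands $S_0$ omitted, provided that $(x,\eta)$ is nondegenerate, all $x_i\ge-\frac12$, and $\ep_i=1$ whenever $x_i=-\frac12$. Otherwise put $\pi(x,\eta)=0$.

We use two operations. A \emph{step} $x\to x'$ at $(\rho,z)$ replaces an entry $z$ which occurs exactly once in $x_\rho$ by $z-1$. A \emph{sign change} of $\eta$ is a pair $(\rho,i)$ with $\eta_i\ne\eta_{i+1}$. Given a sign change, $\eta^*$ is obtained by exchanging $\eta_i$ and $\eta_{i+1}$, and $(x^\flat,\eta^\flat)$ by deleting the positions $i$ and $i+1$. The following facts are known.

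\begin{enumerate}
\item[(T1)] (\cite{Ar}; see \cite[Theorem 3.1]{At2}.) If $(\rho,i)$ is a sign change, all entries of $x$ are positive, and $x_i=x_{i+1}=z$ is the only coincidence in $x$, then
\[
\Delta_\rho[z,-z]\rtimes\pi(x^\flat,\eta^\flat)\cong\pi(x,\eta)\oplus\pi(x,\eta^*).
\]
Inducing an irreducible tempered representation of good parity with factors $\Delta_\rho[u,-u]$, $u\notin c_\rho+\Z$, gives an irreducible representation. Every weakly real irreducible tempered representation is obtained in this way from unique data.

\item[(T2)] (\cite[Lemma 4.1, Theorem 4.2]{At2}.) For a step $x\to x'$ at $(\rho,z)$, we have $D_{\rho|\cdot|^z}(\pi(x,\eta))=\pi(x',\eta)$ and $D_{\rho|\cdot|^z}(\pi(x',\eta))=0$.

\item[(T3)] (M{\oe}glin; see \cite[\S3]{Xu}.) Let the \emph{minimal} signed sequence be given by $t=|\delta_\rho|$, $\eta_i=\sgn(\delta_\rho)$ and $x_i=i-1-\sgn(\delta_\rho)c_\rho$. The corresponding representation $\sigma=\pi(x,\eta)$ is supercuspidal, and every supercuspidal representation arises for some $\Sc$ and $\delta$. For real $z$, the representation $\rho|\cdot|^z\rtimes\sigma$ is reducible exactly when $z=\pm k_\rho$, where
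\[
k_\rho\coloneqq\delta_\rho-c_\rho .
\]

\item[(T4)] Let $z\ne0$ and $D=D_{\rho|\cdot|^z}$. If $\pi,\pi',\pi_0$ are irreducible, $D(\pi)=D(\pi')=\pi_0$ and $D(\pi_0)=0$, then $\pi\cong\pi'$. Indeed, both embed in $\rho|\cdot|^z\rtimes\pi_0$ by \cite[Lemma 5.3]{Xu}, and $D(\rho|\cdot|^z\rtimes\pi_0)=\pi_0$ by Tadi\'c's formula.
\end{enumerate}

\subsection{Langlands classification}
\begin{defi}
A \emph{datum} $\lambda$ consists of a nondegenerate signed sequence $(x,\eta)$ and, for each $\rho$, a finite multi-set of pairs $(u,v)\in\R^2$ such that $u+v\in\Z$, $u\le v$, and $u\notin c_\rho+\Z$ if $u=v$. The \emph{entries} of $\lambda$ at $\rho$ are the $x_i$ and all the $u$ and $v$, counted with multiplicity. Put
\[
I(\lambda)\coloneqq\bigtimes_\rho\bigtimes_{(u,v)}\Delta_\rho[u,-v]\rtimes\pi(x,\eta),
\]
where for each $\rho$ the pairs are taken in increasing order of $u-v$.
\end{defi}

Factors belonging to different $\rho$ commute. So by (T1), $I(\lambda)$ is a standard module or zero. We denote its socle by $\pi(\lambda)$. Every weakly real irreducible representation is some $\pi(\lambda)$, for suitable $\Sc$ and $\delta$.

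\begin{lem}\label{inj}
If $\lambda$ and $\lambda'$ have the same entries and $\pi(\lambda)\cong\pi(\lambda')\ne0$, then $\lambda=\lambda'$.
\end{lem}
\begin{proof}
The representation determines the pairs with $u+v\ge0$, and the $x_i\ge0$ with their signs $\ep_i$. The remaining entries come from pairs with $u+v=-1$ and from $x_i=-\frac12$. Those different from $-\frac12$ can be paired in only one way. Those equal to $-\frac12$ all lie in pairs if $c_\rho=0$, and all lie in $x$, with $\ep_i=1$, if $c_\rho=\frac12$. Finally, $\ep$ determines $\eta$.
\end{proof}

\subsection{Graded Hecke algebras}
Let $W_n$ be the group of signed permutations, with generators $s_i=(i,i+1)$ for $i<n$ and the sign change $s_n$ of the last coordinate. The algebra $\HH_n(k)$ is generated by $\C[W_n]$ and $\C[y_1,\dots,y_n]$ with the relations
\[
s_iy_i-y_{i+1}s_i=1\quad(i<n),\qquad s_ny_n+y_ns_n=2k,\qquad s_iy_j=y_js_i\quad(j\ne i,i+1).
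\]
Let $\HH_{m,n-m}$ be the subalgebra generated by all $y_j$ and all $s_i$ with $i\ne m$. An $\HH_{n-m}(k)$-module $N$ and a number $u$ give an $\HH_{m,n-m}$-module $N_{u,m}$. Here $\HH_{n-m}(k)$ acts with its indices shifted by $m$, while $s_i=1$ for $i<m$ and $y_j=u-j+1$ for $j\le m$.

For $\ub n=(n_\rho)_{\rho\in\Sc}$, let $\Rep_{\ub n}$ be the category of representations of finite length whose constituents are subquotients of representations induced from $\sigma$ and $n_\rho$ real twists of each $\rho$.

\begin{thm}[\cite{He,Ro,Lu,So1}; see also \cite{AMS}]\label{hecke}
The categories $\Rep_{\ub n}$ are equivalent to the categories of finite dimensional $\bigotimes_\rho\HH_{n_\rho}(k_\rho)$-modules on which all $y_j$ have real eigenvalues, in such a way that the following hold in the factor indexed by $\rho$.
\begin{enumerate}
\item On Grothendieck groups, $D_{\rho|\cdot|^z}$ corresponds to taking the generalized $z$-eigenspace of $y_1$.
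\item If $m=u+v+1\ge0$, then $\Delta_\rho[u,-v]\rtimes(-)$ corresponds to $N\mapsto\Hom_{\HH_{m,n-m}}(\HH_n(k_\rho),N_{u,m})$.
\end{enumerate}
\end{thm}

Let us explain the normalizations. Heiermann identifies the endomorphism algebra of Bernstein's progenerator with a tensor product of extended affine Hecke algebras, and Lusztig's reduction theorems pass to the graded algebras. We induce the progenerator from the opposite parabolic subgroup, so that Jacquet functors correspond to restriction, and parabolic induction to its right adjoint. The parameter is read off from the reducibility point in (T3). Its sign is immaterial, since $s_n\mapsto-s_n$ identifies $\HH_n(k)$ with $\HH_n(-k)$.

If $k_\rho=0$, the algebra is that of type $D_n$ extended by the $R$-group. In this case $s_n\mapsto-s_n$ is an automorphism, compatible with (1) and (2). We use it to arrange that
\begin{equation}\label{norm}
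\text{$s_1=-1$ on the summand of $\rho\rtimes\sigma$ with $\ep(\rho\boxtimes S_1)=1$.}
\end{equation}

\subsection{Representations of real unitary groups}\label{real}
Fix $\rho$, and integers $p,q\ge0$ with $p-q=\delta$. Put $t=p+q$, $\g=\mathfrak{gl}_t(\C)$, $K=\GL_p(\C)\times\GL_q(\C)$ and $J=\mathrm{diag}(1_p,-1_q)$. Let $\g=\kk\oplus\pp$ be the Cartan decomposition. Define a character $\chi$ of $\kk$ by
\[
\chi(A,B)=\alpha\,\tr A+\beta\,\tr B,\qquad \alpha=\frac{\delta-1}{2}-c,\quad\beta=-\frac{\delta+1}{2}+c.
\]
Note that $\alpha-\beta\in\Z$, $\alpha+\beta=-1$, and that $\alpha,\beta$ depend on $(p,q)$ only through $\delta$.

Let $\HC_{p,q}$ be the category of twists by $\beta\cdot\tr$ of those Harish-Chandra modules of $\U(p,q)$ of finite length whose constituents have real infinitesimal characters. We regard infinitesimal characters as multi-sets of $t$ numbers. The twist merely shifts them, so that the finite dimensional modules have their entries in $c+\Z$. We suppress it from the notation.

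Let $C$ be the Casimir element, normalized to act by $\sum_ix_i^2$ at the infinitesimal character $\{x_i\}$. Let $V$ be the \emph{dual} of the standard representation. On $X\otimes V$, consider the operator
\begin{equation}\label{y}
\tfrac12(C_X-C_{X\otimes V}+1),
\end{equation}
and let $\DD_zX$ be its generalized $z$-eigenspace. If $X$ has an infinitesimal character, then $\DD_zX$ is the component of $X\otimes V$ in which one entry $z$ has been replaced by $z-1$.

Suppose that $p,q\ge1$. Let $e_\pm=e_1\pm e_t$, and let $P$ be the stabilizer of the isotropic line $\C e_+$. Its Levi subgroup is $\C^\times\times\U(p-1,q-1)$, where $w\in\C^\times$ acts on $e_+$ by $w$ and on $e_-$ by $\bar w^{-1}$. For $u+v\in\Z$, put $\xi_{u,v}(w)=(w/|w|)^{u+v}|w|^{u-v}$, and let $\xi_{u,v}\rtimes Y$ be the module obtained by normalized induction from $P$. Its infinitesimal character is that of $Y$ with $u$ and $v$ added, and $C$ acts on it through $u^2+v^2+C_Y$.

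Write $V=L_+\oplus V'\oplus L_-$, where the lines $L_\pm$ are dual to $e_\pm$. The subspaces $L_-$ and $V'\oplus L_-$ are $P$-stable. So $(\xi_{u,v}\rtimes Y)\otimes V$ has a filtration whose successive quotients, from top to bottom, are
\begin{equation}\label{filt}
\xi_{u-1,v}\rtimes Y,\qquad\xi_{u,v}\rtimes(Y\otimes V'),\qquad\xi_{u,v-1}\rtimes Y.
\end{equation}

For a signed sequence $(x,\eta)$ with $p$ plus signs and $q$ minus signs, let $A(x,\eta)$ be the following limit of discrete series. Its Harish-Chandra parameter has the $x_i$ with $\eta_i=+1$ in the $\GL_p$-coordinates and the others in the $\GL_q$-coordinates, and its positive system is given by the order of the indices. The following facts are standard; see \cite{KZ} and \cite[Chapters VII, XI]{KV}.

\begin{enumerate}
\item[(R1)] $A(x,\eta)$ is irreducible if $(x,\eta)$ is nondegenerate, and is zero otherwise.

\item[(R2)] For a step $x\to x'$ at $z$, the functor $\DD_z$ is a translation functor to a parameter which is at least as singular, and $\DD_zA(x,\eta)\cong A(x',\eta)$. It sends irreducible modules with infinitesimal character $x$ to irreducible modules or zero. Each irreducible module with infinitesimal character $x'$ is the image of exactly one of them.

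\item[(R3)] (Hecht--Schmid identity.) In the situation of (T1),
\[
\xi_{z,z}\rtimes A(x^\flat,\eta^\flat)\cong A(x,\eta)\oplus A(x,\eta^*).
\]

\item[(R4)] For a datum $\lambda$ with $t$ entries, the standard module
\[
I^\R(\lambda)\coloneqq\bigtimes_{(u,v)}\xi_{u,v}\rtimes A(x,\eta),
\]
with the pairs in increasing order of $u-v$, has an irreducible socle $L^\R(\lambda)$. This gives a bijection from such data to the irreducible objects of $\HC_{p,q}$. The infinitesimal character of $L^\R(\lambda)$ is the multi-set of entries of $\lambda$.
\end{enumerate}

For the whole set $\Sc$ we choose $(p_\rho,q_\rho)$ with $p_\rho-q_\rho=\delta_\rho$. We write $\HC$ for the analogous category for $\prod_\rho\U(p_\rho,q_\rho)$, and define $A(x,\eta)$, $I^\R(\lambda)$ and $L^\R(\lambda)$ as exterior tensor products.

\section{The functor}\label{sec:functor}
In \S\S\ref{def}--\ref{ind} we write the arguments for one $\rho$. For a product of unitary groups they apply to each factor in turn.

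\subsection{Definition}\label{def}
For $X\in\HC_{p,q}$ and $n\ge0$, put
\[
\Phi_n(X)\coloneqq\{f\in X\otimes V^{\otimes n}\;|\;af=\chi(a)f\text{ for all }a\in\kk\}.
\]
This is an exact functor to finite dimensional spaces, and $\Phi_n(X)=\Phi_{n-1}(X\otimes V)$. If $X$ is irreducible, the action of the centre of $\g$ shows that $\Phi_n(X)\ne0$ for at most one $n$.

Let $s_i$, for $i<n$, exchange the $i$-th and $(i+1)$-st copies of $V$, and let $s_n$ act by $J$ on the last copy. Let $y_j$ be the operator \eqref{y} on $(X\otimes V^{\otimes j-1})\otimes V$, extended by the identity on the remaining copies. The next lemma is the construction of \cite{EFM}. We check it because the value of the parameter matters.

\begin{lem}
These operators make $\Phi_n(X)$ an $\HH_n(k)$-module with $k=\delta-c$.
\end{lem}
\begin{proof}
Put $\Omega=\sum_{i,j}E_{ij}\otimes E_{ji}$, and give $X$ the position $0$ in the tensor product. Then $y_j=-\sum_{0\le i<j}\Omega_{ij}-\frac{t-1}{2}$, and $\Omega$ acts on $V\otimes V$ as the flip. The $y_j$ commute, because the Casimir operators of the modules $X\otimes V^{\otimes j}$ do. This gives all the relations except the one between $s_n$ and $y_n$.

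For that relation, replace $X$ by $X\otimes V^{\otimes n-1}$ and assume $n=1$. Write $\Omega=\Omega_\kk+\Omega_\pp$, and let $V_\pm$ be the eigenspaces of $J$. On $\Phi_1(X)$ we have $a\otimes1=\chi(a)-1\otimes a$ for $a\in\kk$. Hence $\Omega_\kk$ acts by $-(\alpha+p)$ on the part in $X\otimes V_+$, and by $-(\beta+q)$ on the part in $X\otimes V_-$. Since $\alpha+p-\frac{t-1}2=k$ and $\beta+q-\frac{t-1}2=-k$, we get $y_1=ks_1-\Omega_\pp$. As $\Omega_\pp$ anticommutes with $s_1$, the relation follows.
\end{proof}

The eigenvalues of the $y_j$ are real. So we may define an exact functor $\FF$ on $\HC$ by letting $\FF(X)$ be the object of $\bigoplus_{\ub n}\Rep_{\ub n}$ that corresponds to $\bigoplus_{\ub n}\Phi_{\ub n}(X)$ under Theorem \ref{hecke}. Part (1) of that theorem gives
\begin{equation}\label{der}
D_{\rho|\cdot|^z}([\FF(X)])=[\FF(\DD_zX)],
\end{equation}
where $\DD_z$ is applied to the factor indexed by $\rho$.

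\subsection{Subrepresentations}
The centre $Z(\g)$ of the enveloping algebra $U(\g)$ acts on $\Phi_n(X)$ through $X$.

\begin{prop}\label{sub}
Every $\HH_n(k)$-submodule $N\subset\Phi_n(X)$ which is stable under $Z(\g)$ equals $\Phi_n(X')$ for a submodule $X'\subset X$. In particular, if $X$ is irreducible, then $\FF(X)$ is irreducible or zero.
\end{prop}
\begin{proof}
Put $T=V^{\otimes n}$ and $\mathcal A=(U(\g)\otimes\End\,T)^K$. This algebra acts on $\Phi_n(X)$. We begin with a classical reduction (compare \cite{LMc}). Let $X'$ be the submodule generated by the coefficients of the elements of $N$ in a basis of $T$. The action map $(U(\g)\otimes\End\,T)\otimes N\to X'\otimes T$ is a surjection of semisimple $\kk$-modules, and $N$ is $\chi$-isotypic. Hence $\Phi_n(X')=\mathcal AN$. It therefore suffices to prove that $\mathcal A$ acts on $\Phi_n(X)$ through the algebra generated by $\HH_n(k)$ and $Z(\g)$.

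Let $U_m$ be the usual filtration of $U(\g)$, and put $\mathcal A_m=(U_m\otimes\End\,T)^K$. Take the principal symbol, regard it as a function on $\g$ by the trace form, and restrict it to $\pp$. This gives multiplicative maps
\[
\mathcal A_m\longrightarrow(\C[\pp]_m\otimes\End\,T)^K .
\]
As $K$ is reductive, an element of the kernel is, modulo $\mathcal A_{m-1}$, of the form $\sum_iu_ia_i\otimes e_i$ for a $K$-invariant tensor $\sum_iu_i\otimes a_i\otimes e_i\in U_{m-1}\otimes\kk\otimes\End\,T$. On $\Phi_n(X)$ this acts in the same way as
\[
\sum_iu_i\otimes e_i\,(\chi(a_i)-a_i|_T)\in\mathcal A_{m-1}.
\]
By induction on $m$, it remains to show that the symbols of $W_n$, of the $y_j$ and of $Z(\g)$ generate $(\C[\pp]\otimes\End\,T)^K$. As functions of $\zeta\in\pp$, these symbols include the constants $w\in W_n$, the action of $-\zeta$ on the $j$-th copy of $V$, and the traces $\tr(\zeta^j)$.

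A $K$-equivariant homogeneous polynomial map $\pp\to\End\,T$ of degree $m$ can be written as
\[
\zeta\longmapsto\tr_{V^{\otimes m}}\big(e\cdot(\zeta^{\otimes m}\otimes1_T)\big),\qquad e\in\End_K(V^{\otimes m}\otimes T).
\]
By the first fundamental theorem for $\GL_p\times\GL_q$, the space $\End_K(V^{\otimes m+n})$ is spanned by the image of $W_{m+n}$. For $e\in W_{m+n}$, the map above is a product of traces of words in $\zeta$ and $J$, a permutation of the factors of $T$, and a tensor product of $n$ words in $\zeta$ and $J$. Since $J\zeta=-\zeta J$, each word is $\pm\zeta^j$ or $\pm\zeta^jJ$, and $\tr(\zeta^jJ)=0$ for $j\ge1$. So the map lies in the algebra generated by our symbols.
\end{proof}

\subsection{Parabolic induction}\label{ind}
\begin{prop}\label{induction}
For $Y\in\HC_{p-1,q-1}$ and real $u,v$ with $u+v\in\Z$, we have
\[
\FF(\xi_{u,v}\rtimes Y)\cong\Delta_\rho[u,-v]\rtimes\FF(Y).
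\]
\end{prop}
\begin{proof}
Put $X=\xi_{u,v}\rtimes Y$ and $m=u+v+1$. By Frobenius reciprocity, evaluation at the identity is a $W_n$-isomorphism from $\Phi_n(X)$ onto the subspace of $\xi_{u,v}\otimes Y\otimes V^{\otimes n}$ on which the compact part of the Levi subgroup acts by $\chi$. The circle in $\C^\times$ has weight $u+v$ on $\xi_{u,v}$, weight $-1$ on $L_\pm$, weight $0$ on $V'$, and weight $\alpha+\beta=-1$ on $\chi$. So exactly $m$ of the $n$ tensor factors must lie in $L_+\oplus L_-$. In particular, $\Phi_n(X)=0$ unless $0\le m\le n$, which settles the case $m<0$. For $0\le m\le n$, since $J$ exchanges $L_+$ and $L_-$, we obtain
\begin{equation}\label{dec}
\Phi_n(X)=\bigoplus_{w\in W_n/(\Sy_m\times W_{n-m})}wR,\qquad R=L_+^{\otimes m}\otimes\Phi_{n-m}(Y).
\end{equation}

Suppose first that $m=0$. Then \eqref{dec} is a $W_n$-isomorphism $\Phi_n(X)\cong\Phi_n(Y)$. We have just seen that $\Phi_{n-1}$ kills the two outer terms of \eqref{filt}. Hence this isomorphism factors as
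\[
\Phi_{n-1}(X\otimes V)\cong\Phi_{n-1}(\xi_{u,v}\rtimes(Y\otimes V'))\cong\Phi_{n-1}(Y\otimes V').
\]
The operator \eqref{y} preserves the filtration. On the middle term it is induced by $\frac12(C_Y-C_{Y\otimes V'}+1)$, because the contributions $u^2+v^2$ cancel. So the isomorphism commutes with $y_1$. Since $y_1$ and $W_n$ generate $\HH_n(k)$, it is an isomorphism of $\HH_n(k)$-modules.

Now let $m>0$. Taking the top quotient in \eqref{filt} $m$ times gives a $\g$-map
\[
X\otimes V^{\otimes m}\longrightarrow X_m\coloneqq\xi_{u-m,v}\rtimes Y .
\]
It is induced by the projection $V^{\otimes m}\to L_+^{\otimes m}$, so it is $\Sy_m$-invariant. For $j\le m$ it carries $y_j$ to the scalar $\frac12((u-j+1)^2-(u-j)^2+1)=u-j+1$. Apply $\Phi_{n-m}$, and use the first case for $X_m$. We get an $\HH_{m,n-m}$-map $\Phi_n(X)\to\Phi_{n-m}(Y)_{u,m}$, which in terms of \eqref{dec} is the projection onto $R$. Its adjoint is an $\HH_n(k)$-map
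\[
\Phi_n(X)\longrightarrow\Hom_{\HH_{m,n-m}}(\HH_n(k),\Phi_{n-m}(Y)_{u,m}).
\]
As a $W_n$-module the target is coinduced from $\Sy_m\times W_{n-m}$, so this map is bijective by \eqref{dec}. Now apply Theorem \ref{hecke} (2).
\end{proof}

\subsection{Tempered representations}
The idea of separating the entries and returning by derivatives is M{\oe}glin's (see \cite[\S3]{At2}). Here we apply it to both sides at once.

\begin{prop}\label{tempered}
For every signed sequence, $\FF(A(x,\eta))\cong\pi(x,\eta)$.
\end{prop}
\begin{proof}
Put $B(x,\eta)=\FF(A(x,\eta))$. It is irreducible or zero by Proposition \ref{sub}. By \eqref{der} and (R2), it satisfies the same two identities (T2) as $\pi(x,\eta)$.

We first claim that if $B(x,\eta)\cong\pi(x,\eta')\ne0$ for one $x$, then $B(x'',\eta)\cong\pi(x'',\eta')$ for all $x''$. Choose a strictly increasing $x^0$ whose entries exceed all those of $x$ and $x''$. Both $x$ and $x''$ are reached from $x^0$ by steps: lower the first entry to its final value, then the second, and so on. The entries of $x$ are at least $-\frac12$, so each step on the way to $x$ is at some $z>0$. Applying (T4) to these steps in reverse order gives $B(x^0,\eta)\cong\pi(x^0,\eta')$. Taking derivatives along the way to $x''$ proves the claim.

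In this situation we write $\eta\leadsto\eta'$. Note that $\eta'$ is determined by $\eta$, since it is determined by $\pi(x^0,\eta')$. We prove $\eta\leadsto\eta$ by induction on the total length of $\eta$.

If $\eta$ has no sign change, take the minimal signed sequence of (T3). The unitary groups are then compact and $A(x,\eta)=\chi$, so $B(x,\eta)=\sigma=\pi(x,\eta)$.

Otherwise choose a sign change $(\rho,i)$, and choose $x$ as in (T1). By (R3), Proposition \ref{induction}, the induction hypothesis and (T1),
\[
B(x,\eta)\oplus B(x,\eta^*)\cong\Delta_\rho[z,-z]\rtimes\pi(x^\flat,\eta^\flat)\cong\pi(x,\eta)\oplus\pi(x,\eta^*).
\]
So either $\eta\leadsto\eta$, or both $\eta\leadsto\eta^*$ and $\eta^*\leadsto\eta$. Assume the latter. Different sign changes give different $\eta^*$, so $(\rho,i)$ must be the only sign change of $\eta$.

Suppose that $\eta_\rho$ has length at least $3$. Then for some $j\in\{i-1,i+1\}$ we have $\eta_j=\eta_{j+1}$ and $\eta^*_j\ne\eta^*_{j+1}$. Take $x$ with positive entries whose only coincidence is $x_j=x_{j+1}$. Then $B(x,\eta)=0$ by (R1), while $\pi(x,\eta^*)\ne0$. This is a contradiction.

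Hence $\eta_\rho$ has length $2$, and by symmetry we may assume that $\eta_\rho=(+,-)$. Take $x_\rho=(-c,-c)$, and take the minimal sequence at every other element of $\Sc$. The $K$-types of the $\U(1,1)$-module $A(x_\rho,\eta_\rho)$ are $(-c-\frac12-j,\,-c+\frac12+j)$ for $j\ge0$, and $\chi=(-c-\frac12,\,c-\frac12)$.
\begin{itemize}
\item If $c=\frac12$, then $\chi$ is the lowest $K$-type. So $B(x,\eta)=\sigma$, whereas $\pi(x,\eta^*)=0$.
\item If $c=0$, then $\Phi_1(A(x_\rho,\eta_\rho))$ is the tensor product of the lowest $K$-type with $V_-$, on which $s_1=-1$. So $B(x,\eta)\cong\pi(x,\eta)\not\cong\pi(x,\eta^*)$ by \eqref{norm}.
\end{itemize}
Both cases contradict $\eta\leadsto\eta^*$.
\end{proof}

\subsection{Standard modules and irreducible representations}
We can now prove Theorem \ref{main2} in its precise form.

\begin{thm}\label{functor}
The exact functor $\FF$ has the following properties.
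\begin{enumerate}
\item For every datum $\lambda$, we have $\FF(I^\R(\lambda))\cong I(\lambda)$ and $\FF(L^\R(\lambda))\cong\pi(\lambda)$.
\item If $X$ has an infinitesimal character, every subrepresentation of $\FF(X)$ is $\FF(X')$ for a submodule $X'\subset X$.
\item If $\min(p_\rho,q_\rho)=n_\rho$ for all $\rho$, every object of $\Rep_{\ub n}$ is isomorphic to $\FF(X)$ for some $X\in\HC$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) The first isomorphism follows from Propositions \ref{induction} and \ref{tempered}. By exactness, $\FF(L^\R(\lambda))$ is a subrepresentation of $I(\lambda)$, so it is $\pi(\lambda)$ or zero by Proposition \ref{sub}. Suppose that $I(\lambda)\ne0$. Then $\pi(\lambda)\cong\FF(L^\R(\lambda'))$ for some constituent $L^\R(\lambda')$ of $I^\R(\lambda)$. By what we have just said, $\pi(\lambda)\cong\pi(\lambda')$. Since $\lambda$ and $\lambda'$ have the same entries, Lemma \ref{inj} gives $\lambda'=\lambda$.

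(2) This is Proposition \ref{sub}.

(3) We again write the proof for one $\rho$. Let $N$ be a finite dimensional $\HH_n(k)$-module with real eigenvalues. The minimal parabolic subgroup of $\U(p,q)$ has Levi subgroup $(\C^\times)^n\times\U(|\delta|)$. Let $(w_j)\in(\C^\times)^n$ act on $N$ by $\prod_j|w_j|^{2y_j}$, and let $X$ be induced from $N\otimes\chi$.

The proof of Proposition \ref{induction} is unchanged if $u$ is an endomorphism of $Y$ and $v=m-1-u$, and the isomorphism it gives is natural in $(Y,u)$. Applying it $n$ times with $m=1$, we get
\[
\Phi_n(X)\cong\Hom_{\C[y_1,\dots,y_n]}(\HH_n(k),N),
\]
and the right hand side contains $N$ as a submodule. By the Harish-Chandra homomorphism, an element of $Z(\g)$ acts on $X$ as the endomorphism induced by a polynomial $f(y_1,\dots,y_n)$ acting on $N$. This polynomial is symmetric in the $2n$ quantities $\pm y_j$, so it is $W_n$-invariant and hence central in $\HH_n(k)$. Thus the element acts on $\Phi_n(X)$ as $f\in\HH_n(k)$, and $N$ is stable under $Z(\g)$. Proposition \ref{sub} completes the proof.
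\end{proof}

Write $[L^\R(\lambda)]=\sum_{\lambda'}M(\lambda',\lambda)[I^\R(\lambda')]$. These integers are computed by the Kazhdan--Lusztig--Vogan algorithm \cite{LV,Vo}.

\begin{cor}\label{all}
For every weakly real irreducible representation $\pi(\lambda)$, and every datum $\lambda'$ with the same entries as $\lambda$, the multiplicity of $\pi(\lambda)$ in $I(\lambda')$ equals that of $L^\R(\lambda)$ in $I^\R(\lambda')$. Moreover,
\[
[\pi(\lambda)]=\sum_{\lambda'}M(\lambda',\lambda)[I(\lambda')],
\]
and the nonzero $I(\lambda')$ in this sum are pairwise non-isomorphic standard modules.
\end{cor}
\begin{proof}
Apply $\FF$, and use Theorem \ref{functor} (1) and Lemma \ref{inj}.
\end{proof}

\section{Determinantal formula}\label{sec:det}
We now make Corollary \ref{all} explicit in good parity, and lift it to a resolution when possible.

\subsection{Statement}
Let $\pi=\pi(\lambda)\ne0$ be of good parity. We take $\lambda$ with all its entries at $\rho$ in $c_\rho+\Z$, and now let $x=(x_\rho)$ denote \emph{all} the entries of $\lambda$, in increasing order. We call $x$ \emph{regular} if no $x_\rho$ has a repeated entry. Let $p_\rho+q_\rho$ be the length of $x_\rho$, with $p_\rho-q_\rho=\delta_\rho$ as before.

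In this section a clan is a family $\gamma=(\gamma_\rho)$ of clans of signatures $(p_\rho,q_\rho)$, and $Q_\gamma$ is the corresponding orbit on the product of the flag varieties. The length $\ell(\gamma)$ is the sum of the lengths of the $\gamma_\rho$. For one $\rho$ it is given by \cite{Ya}
\[
\ell(\gamma)=\sum_{\{i<j\}}\big(j-i-\#\{\text{pairs }\{a<b\}\text{ with }a<i<b<j\}\big).
\]
The coefficient of $\qq^j$ in $P_{\gamma',\gamma}(\qq)$ is the dimension of the local intersection cohomology of $\overline{Q_\gamma}$ in degree $2j$ at a point of $Q_{\gamma'}$. The odd degrees vanish \cite{LV}.

Restricting $x$ to the singletons of $\gamma$ gives a signed sequence $(x^\gamma,\eta^\gamma)$. As in Definition \ref{clan}, put
\[
I(\gamma,x)\coloneqq\bigtimes_\rho\bigtimes_{\{i<j\}}\Delta_\rho[x_i,-x_j]\rtimes\pi(x^\gamma,\eta^\gamma).
\]
The pairs with $x_i=x_j$ come last and are unitarily induced, so this is a direct sum of standard modules.

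\begin{thm}\label{det}
Among the clans $\gamma$ such that $I(\lambda)$ is a direct summand of $I(\gamma,x)$, there is a smallest one. For this $\gamma$, the following hold.
\begin{enumerate}
\item In the Grothendieck group,
\[
[\pi]=\sum_{\gamma'\le\gamma}(-1)^{\ell(\gamma)-\ell(\gamma')}P_{\gamma',\gamma}(1)\,[I(\gamma',x)].
\]
\item If $P_{\gamma',\gamma}=1$ for all $\gamma'\le\gamma$ with $I(\gamma',x)\ne0$, then there is an exact sequence
\[
0\to\pi\to J^0\to J^1\to\dots\to J^{\ell(\gamma)}\to0,\qquad J^a=\bigoplus_{\substack{\gamma'\le\gamma\\ \ell(\gamma')=\ell(\gamma)-a}}I(\gamma',x).
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{reg}
If $x$ is regular, the nonzero $I(\gamma',x)$ are pairwise non-isomorphic standard modules, and conditions {\rm(a), (b), (c)} of Theorem \ref{main} are equivalent. If in addition all entries of $x$ are non-negative, these conditions hold if and only if $\overline{Q_\gamma}$ is rationally smooth.
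\end{cor}
\begin{proof}
For regular $x$, the clans correspond bijectively to the data with entries $x$. So the first assertion is Lemma \ref{inj}, and the coefficients of $[\pi]$ are the numbers $\pm P_{\gamma',\gamma}(1)$ with $I(\gamma',x)\ne0$. For $\gamma'\le\gamma$, the polynomial $P_{\gamma',\gamma}$ has non-negative coefficients and a nonzero constant term. Hence (a) implies (b). Theorem \ref{det} (2) shows that (b) implies (c), and taking the Euler characteristic shows that (c) implies (a). If the entries are non-negative, then no $I(\gamma',x)$ vanishes.
\end{proof}

The rationally smooth orbit closures are described by pattern avoidance in \cite{Mc}.

\subsection{Examples}
\begin{ex}
Let $\LL=(X,l,\eta)$ be a ladder datum in the sense of \cite[Definition 3.1]{At1}. For each $\rho$, its clan pairs $j$ with $t+1-j$ for $j\le l$, and has the sign $\eta$ at every other position. This is the clan of the open orbit, so $L^\R(\lambda)$ is finite dimensional and all $P_{\gamma',\gamma}$ are $1$. Therefore
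\[
[\pi(\LL)]=\sum_{\gamma'}(-1)^{\operatorname{codim}Q_{\gamma'}}[I(\gamma',x)],
\]
the sum being over all clans. The resolution is the image of the resolution of a finite dimensional module by standard modules (compare \cite{Jo}). Conversely, every nonzero image of an irreducible finite dimensional module is a ladder representation, as one sees by deleting the pairs with $x_i+x_j=-1$.

In \cite[Example 4.4]{At1}, we have $x=(-1,0,1,2,3)$ and $(p,q)=(3,2)$. A term is nonzero exactly when the first position belongs to a pair, which gives $4\cdot6=24$ terms. In \cite[Example 4.5]{At1}, we have $(p,q)=(1,4)$, and all $15$ clans contribute. These are the numbers found there after projection and cancellation.
\end{ex}

\begin{ex}\label{ex2}
Let $\gamma=1{+}{-}1$, and let $E\subset\C^4$ be the $(+1)$-eigenspace of $J$. Then $\overline{Q_\gamma}$ is the set of flags $(F_i)$ with $F_2\cap E\ne0$. It is the preimage of a three-dimensional quadric cone in the Grassmannian, with vertex $F_2=E$. Hence $P_{\gamma',\gamma}=1$ for all $\gamma'\le\gamma$, except that $P_{{+}{+}{-}{-},\gamma}=1+\qq$.

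For $x=(-1,0,1,2)$, only the clans whose first position belongs to a pair contribute. This gives Example \ref{ex0}, where the resolution exists although $\overline{Q_\gamma}$ is singular. For $x=(0,1,2,3)$ and the same $\rho$, the representation $\pi(0^+,1^-,2^-,3^+)$ has coefficient $-2$ in $[L(\Delta_\rho[0,-3];\pi(1^+,2^+))]$. So the latter has no resolution as in (c).
\end{ex}

\begin{ex}
Let $\rho$ be trivial, and consider $\pi=L(\Delta_\rho[0,-1];\pi(1^+))$ for $\Sp_6(F)$. Here $x=(0,1,1)$ is not regular. Both $11{+}$ and $1{+}1$ give the standard module of $\pi$, and the smaller clan is $11{+}$. Below it are ${+}{-}{+}$ and ${-}{+}{+}$, and the second gives zero. We obtain
\[
0\to\pi\to\Delta_\rho[0,-1]\rtimes\pi(1^+)\to\pi(0^+,1^+,1^+)\to0.
\]
\end{ex}

\subsection{Proof of Theorem \ref{det}}
Define $I^\R(\gamma',x)$ in the same way as $I(\gamma',x)$, with $\xi_{x_i,x_j}$ and $A(x^{\gamma'},\eta^{\gamma'})$ in place of the $p$-adic factors. For each $\rho$, put $x_i^0=c+M(x_i-c)+i+M'$, with integers $M>2t$ and $M'$ large. Then $x^0$ is regular and its entries exceed those of $x$. Moreover, an ordering of pairs that is increasing for $x_i^0-x_j^0$ is also increasing for $x_i-x_j$.

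Pass from $x^0$ to $x$ by steps, as in the proof of Proposition \ref{tempered}, and let $\mathsf T$ be the composite of the corresponding functors $\DD_z$. At each step $z$ occurs only once among the entries, so only one term of \eqref{filt} contributes to $\DD_z$. Together with (R2), this gives $\mathsf TI^\R(\gamma',x^0)\cong I^\R(\gamma',x)$. By Propositions \ref{induction} and \ref{tempered}, the exact functor $\Psi=\FF\circ\mathsf T$ therefore satisfies
\begin{equation}\label{psi}
\Psi(I^\R(\gamma',x^0))\cong I(\gamma',x).
\end{equation}
Let $L^\R(\gamma',x^0)$ be the socle of $I^\R(\gamma',x^0)$. By (R2), Theorem \ref{functor} (1) and Lemma \ref{inj}, each $\Psi(L^\R(\gamma',x^0))$ is irreducible or zero, and there is exactly one clan $\gamma$ with $\Psi(L^\R(\gamma,x^0))\cong\pi$.

We now use Beilinson--Bernstein localization \cite{BB,Vo,HMSW}. It identifies the objects of $\HC$ with infinitesimal character $x^0$ with the $K$-equivariant coherent $\mathcal D$-modules on the flag variety. The inclusion $i_{\gamma'}$ of $Q_{\gamma'}$ is an affine morphism, so $i_{\gamma'*}$ is exact. The stabilizers are connected, so every equivariant connection on $Q_{\gamma'}$ is a direct sum of copies of $\mathcal O$. The module $i_{\gamma'*}\mathcal O$ corresponds to $I^\R(\gamma',x^0)$. Its socle is the intersection cohomology module $\mathcal M_{\gamma'}$ of $\overline{Q_{\gamma'}}$, and corresponds to $L^\R(\gamma',x^0)$.

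Let us check that $\gamma$ is the clan in the statement. By \eqref{psi}, $\pi$ embeds in $I(\gamma,x)$. This is a direct sum of standard modules, so one of the summands is $I(\lambda)$. If $I(\lambda)$ is a summand of $I(\gamma',x)$, then $L^\R(\gamma,x^0)$ is a constituent of $I^\R(\gamma',x^0)$, by the uniqueness of $\gamma$. Comparing supports gives $\gamma\le\gamma'$.

Finally, filter $\overline{Q_\gamma}$ by the codimension of the orbits. The associated local cohomology (Cousin) spectral sequence is
\[
E_1^{a,b}=\bigoplus_{\substack{\gamma'\le\gamma\\ \ell(\gamma')=\ell(\gamma)-a}}i_{\gamma'*}\mathcal H^{a+b}(i_{\gamma'}^!\mathcal M_\gamma)\ \Longrightarrow\ \mathcal H^{a+b}(\mathcal M_\gamma).
\]
Let $p_j(\gamma')$ be the coefficient of $\qq^j$ in $P_{\gamma',\gamma}$. Since $\mathcal M_\gamma$ is self-dual, $\mathcal H^{a+b}(i_{\gamma'}^!\mathcal M_\gamma)$ has rank $p_j(\gamma')$ if $b=-2j$ with $j\ge0$, and is zero for all other $b$. Apply the exact functor $\Psi$. By \eqref{psi}, we obtain a spectral sequence of representations of $G_n$ with
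\[
E_1^{a,-2j}=\bigoplus_{\substack{\gamma'\le\gamma\\ \ell(\gamma')=\ell(\gamma)-a}}I(\gamma',x)^{\oplus p_j(\gamma')}
\]
and no other nonzero terms. It converges to $\pi$, placed in degree $0$. Its Euler characteristic is the formula in (1). Under the hypothesis of (2), the only nonzero row is $b=0$, and $E_1^{a,0}=J^a$. So the complex $J^\bullet$ has cohomology $\pi$ in degree $0$ and no other cohomology. This proves (2). \qed

\end{document}
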